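\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ba}{\backslash}
\newcommand{\G}{\mathbb{G}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ev}{\mathcal{E}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Approximating the Tutte polynomials of embedded graphs]{Approximating the Tutte polynomials of embedded graphs in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
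We show that, on any fixed surface or pseudo-surface, each of the four topological Tutte polynomials of Huggett and Moffatt has a randomised approximation scheme at every positive point, running in quasi-polynomial time. The same holds for the classical Tutte polynomial $T(G;x,y)$ at every point with $x,y>1$. In particular, the ferromagnetic Potts model on planar graphs can be approximated in time $m^{O(\log m)}$, where $m$ is the number of edges, for every number of colours and at every temperature. This includes the first-order transitions at which the usual Markov chains are exponentially slow. The algorithm holds fixed a few boundary curves of a random ribbon subgraph, and recursively resamples the pieces into which they cut the surface.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Huggett and Moffatt \cite{HM} identified four types of embedded graph, and constructed the Tutte polynomial of each type.
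\begin{center}
\begin{tabular}{|l|l|}
\hline
\textbf{Polynomial} & \textbf{Embeddings}\\ \hline
$T_{ps}$ & arbitrary, in pseudo-surfaces\\ \hline
$T_{cps}$ & cellular, in pseudo-surfaces\\ \hline
$T_{s}$ & arbitrary, in surfaces\\ \hline
$T_{cs}$ & cellular, in surfaces\\ \hline
\end{tabular}
\end{center}
These polynomials are universal for their deletion-contraction relations, so an algorithm that evaluates them evaluates all of the associated deletion-contraction invariants. Exact evaluation is $\#\mathrm{P}$-hard at almost every point, already for plane graphs \cite{Ve}. Our aim here is to evaluate them approximately wherever all of their variables are positive.

An \emph{approximation scheme} for a positive graph parameter $Z$ takes a graph and a number $0<\varepsilon<1$, and returns a number that lies within a factor $e^{\varepsilon}$ of $Z$ with probability at least $3/4$. For graphs with $m\geq2$ edges, we call the scheme \emph{quasi-polynomial} if it runs in time $m^{O(\log m)}\varepsilon^{-O(1)}$.

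\begin{theorem}\label{t.main}
Fix a pseudo-surface $\check\Sigma$ and positive algebraic numbers $w,x,y,z$. Then $T_{ps}(\G;w,x,y,z)$ has a quasi-polynomial approximation scheme for graphs embedded in $\check\Sigma$. The same holds for $T_{cps}$, $T_s$ and $T_{cs}$, on their respective domains, at every positive algebraic point.
\end{theorem}

The result is new, to the best of our knowledge, even when $\check\Sigma$ is the sphere.

\begin{corollary}\label{c.main}
Fix a surface and algebraic numbers $x,y>1$. Then the classical Tutte polynomial $T(G;x,y)$ has a quasi-polynomial approximation scheme for graphs embedded in that surface. In particular, so does the partition function of the ferromagnetic $q$-state Potts model on planar graphs, for every $q$ and at every temperature.
\end{corollary}

We also obtain a sampling algorithm, and the edges may be given different weights (see Theorem~\ref{t.rg}).

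The rest of this section places these results in context and describes the idea of the proof. Section~\ref{s.2} sets up ribbon graphs, boundary conditions and interfaces. Section~\ref{s.3} constructs the algorithm for ribbon graphs, using two propositions whose proofs are left to Section~\ref{s.5}. Section~\ref{s.4} deduces the results for the whole family of polynomials.

We use the terminology of \cite{HM} for embedded graphs, and refer to \cite{LP} for the basic theory of reversible Markov chains.

\subsection{A review of approximating the Tutte polynomial}

Put $q=(x-1)(y-1)$. For $x,y>1$, the Tutte polynomial is, up to a simple factor, the partition function of the random-cluster model with cluster weight $q$. Welsh conjectured that it has a fully polynomial approximation scheme throughout this quadrant (see \cite{We,AFW}). Such schemes were found for $q=2$ by Jerrum and Sinclair \cite{JS}, and for $q\leq1$ by Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}. For $q>2$, Goldberg and Jerrum \cite{GJ1} showed that the problem on general graphs is at least as hard as $\#\mathrm{BIS}$, the problem of approximately counting independent sets in bipartite graphs.

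Their reduction does not apply to planar graphs, and their hardness results for planar graphs \cite{GJ2} lie outside this quadrant. There is an exact algorithm for planar graphs that takes time $2^{O(\sqrt m)}$ \cite{SIT}. Efficient algorithms are known on particular lattices. For example, Blanca and Sinclair \cite{BS} treat boxes in $\mathbb Z^2$ away from the critical point, and Borgs, Chayes, Helmuth, Perkins and Tetali \cite{BCHPT} treat $\mathbb Z^d$ at all temperatures when $q$ is large.

The main difficulty arises when $q>4$. The phase transition on $\mathbb Z^2$ is then discontinuous \cite{DGHMT}, and Gheissari and Lubetzky \cite{GL} showed that at the critical point the Glauber, Swendsen--Wang and Chayes--Machta dynamics on a torus take time exponential in its side length. A general embedded graph can contain many competing phases, nested inside one another in positions that an algorithm is not told.

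\begin{remark}
By Corollary~\ref{c.main}, approximation on a fixed surface is not NP-hard at any point with $x,y>1$, unless NP has randomised quasi-polynomial algorithms. The analogous statement holds for $\#\mathrm{BIS}$-hardness. By \cite{GJ1}, removing the restriction on the surface would give a quasi-polynomial scheme for $\#\mathrm{BIS}$. We do not obtain a fully polynomial scheme, so what we prove is a quasi-polynomial form of Welsh's conjecture on each surface.
\end{remark}

\subsection{Choosing what to hold fixed}

Suppose that we can already deal with graphs having at most $2m/3$ edges. If we hold fixed a part of a random subgraph that cuts the rest into pieces of this size, then we can resample all of the rest in one step, and can change its boundary conditions while doing so.

We remove the edges one at a time, so that they leave a growing hole in the surface. On the hole we allow only boundary conditions made of a bounded number of wired and free intervals. There are polynomially many of these, and we run a Markov chain that moves between them.

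The true boundary condition on the hole, induced by the removed edges, is far more complicated than any of ours. The key observation is that this does not matter to the part we hold fixed, provided that this part is made of entire interfaces, of which only boundedly many reach the hole. Under any boundary condition whatever, such a system of interfaces is at most polynomially more likely than under one of our simple ones. This lets us follow a single random subgraph through the whole process of removal. We lose one polynomial factor in total, instead of one factor at each step.

Several ingredients are classical. The chain is a form of simulated tempering \cite{MP}, and its weights are learned in stages, as in the permanent algorithm of Jerrum, Sinclair and Vigoda \cite{JSV}. We pass from estimates to samples by the method of Jerrum, Valiant and Vazirani \cite{JVV}. The separators come from the fundamental-cycle argument of Lipton and Tarjan \cite{LT}, extended to surfaces as in \cite{GHT,DMW}. Using crossings and monotonicity to screen a boundary condition is standard for the random-cluster model \cite{Gr}, and underlies the mixing bounds of \cite{LS,GL}. Those bounds need estimates of crossing probabilities on the square lattice, whereas we need no such estimates.

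\section{Ribbon graphs and their interfaces}\label{s.2}

\subsection{Ribbon graphs and their partition functions}

Let $\G=(V,E)$ be a ribbon graph and $A\subseteq E$. We write $r(A)$, $k(A)$, $b(A)$ and $\gamma(A)$ for the rank, number of components, number of boundary components and Euler genus of the spanning ribbon subgraph on $A$. Thus
\begin{equation}\label{e.euler}
b(A)=2k(A)-|V|+|A|-\gamma(A).
\end{equation}
Deletion and contraction are those of ribbon graphs. Neither increases Euler genus, and $b_{\G/e}(A)=b_{\G}(A\cup e)$. Adding or removing one edge changes $b(A)$ by at most one. See \cite{EMM} for these facts.

Given $t>0$ and \emph{activities} $\lambda_e>0$, put $\lambda^A=\prod_{e\in A}\lambda_e$ and
\[
\wt(A)=\lambda^At^{b(A)},\qquad Z(\G)=\sum_{A\subseteq E}\wt(A),\qquad \mu_{\G}(A)=\frac{\wt(A)}{Z(\G)}.
\]
Then $Z$ is multiplicative over components, and $Z(\G)=Z(\G\ba e)+\lambda_eZ(\G/e)$. We call the edges in $A$ \emph{open} and the others \emph{closed}.

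\begin{theorem}\label{t.rg}
Fix $g\geq0$ and $t\geq1$. Let $\G$ be a ribbon graph of Euler genus at most $g$ with $m\geq 2$ edges and no isolated vertices. Let $M\geq\max\{m,10\}$ be such that $2^{-M}\leq\lambda_e\leq2^M$ for every $e$. Then in time $M^{O(\log m)}\varepsilon^{-2}$ we can
\begin{enumerate}
\item estimate $Z(\G)$ within a factor $e^\varepsilon$, with probability at least $3/4$; and
\item sample from a distribution within total variation distance $\varepsilon$ of $\mu_{\G}$.
\end{enumerate}
\end{theorem}

We count arithmetic operations, and allow coins of any computed bias. The logarithms of the weights that occur are polynomially bounded in $M$, so for fixed algebraic parameters the usual rounding gives a quasi-polynomial bound on bit operations.

In the proof of Theorem~\ref{t.rg}, \emph{bounded} means bounded in terms of $g$ and $t$. We write $X\lesssim Y$ if $X\leq m^CY$ for some bounded $C$.

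\subsection{A review of the random-cluster model}

Let $q\geq1$, and let $(V,E)$ be a graph with edge weights $v_e>0$. A \emph{wiring} $\alpha$ is a set of additional edges, regarded as always open. The \emph{random-cluster measure} with this wiring is
\[
\phi^\alpha(A)\ \propto\ v^Aq^{-r(A\cup\alpha)},\qquad A\subseteq E.
\]
We use two standard properties \cite[Chapters 3 and 4]{Gr}. First, given the states of all edges outside a set $F$, the law on $F$ is a random-cluster measure, in which the open edges outside $F$ join the wiring. Second, enlarging the wiring makes the measure stochastically larger. That is, it does not decrease the mean of any increasing function.

By \eqref{e.euler}, on a ribbon graph of Euler genus at most $g$ we have
\begin{equation}\label{e.rc}
\wt(A)\ \propto\ v^Aq^{-r(A)}\,t^{-\gamma(A)},\qquad\text{where } q=t^2,\ v_e=t\lambda_e .
\end{equation}
So for $t\geq1$ the measure $\mu_\G$ is within a factor $t^g$ of a random-cluster measure, and this remains true after conditioning.

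\subsection{Tiles and boundary conditions}\label{s.tiles}

Let $\G$ be connected, with $m\geq3$ edges, and regard it as cellularly embedded in a closed surface $\Sigma$. Colour its vertices black, put a white vertex in each face, and join this to every corner of the face. The new edges, which we call \emph{sides}, divide $\Sigma$ into $m$ quadrilateral \emph{tiles}. Each tile has one edge of $\G$ as its black diagonal, and we identify the tile with that edge.

The \emph{medial graph} has a vertex in each tile and an edge across each side. Fix a rooted spanning tree $T$ of it. Order the tiles $e_1,\dots,e_m$ so that each comes after its parent, and put $E_s=\{e_{s+1},\dots,e_m\}$.

For $1\leq s\leq m$, gluing $e_1,\dots,e_s$ along the sides crossed by $T$ gives a polygon $\Delta_s$ whose interior is an open disc in $\Sigma$. Its corners are alternately black and white. Distinct corners or sides of $\Delta_s$ may coincide in $\Sigma$. The polygon $\Delta_{s+1}$ keeps all the corners of $\Delta_s$, and gains one of each colour. The vertices of $\G$ at the black corners of $\Delta_s$ are the \emph{boundary vertices} at level $s$.

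The following definition involves a constant $K=K(g)\geq1$, which will be supplied by Proposition~\ref{p.comp}.

\begin{definition}
An \emph{ensemble} of \emph{level} $s$ is a pair $\tau=(s,B)$, where $B$ is a set of black corners of $\Delta_s$ that is a union of at most $K$ intervals in their cyclic order. Its ribbon graph $\G_\tau$ is obtained by deleting $e_1,\dots,e_s$ and then, if $B\neq\emptyset$, joining a new vertex inside $\Delta_s$ to the corners in $B$ and contracting the new edges.
\end{definition}

So $\G_\tau$ has edge set $E_s$ and Euler genus at most $g$. We write $\wt_\tau$, $Z_\tau$ and $\mu_\tau$ for its weights, partition function and measure. There are $m^{O(K)}$ ensembles. Both $\G\ba e_1$ and $\G/e_1$ occur at level $1$, and the ribbon graphs at level $m$ are edgeless.

\subsection{Interfaces and views}

Let $A\subseteq E_s$. In each tile of $E_s$ draw two disjoint \emph{segments} joining midpoints of sides. They cut off the two white corners if the tile is open, and the two black corners if it is closed.

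Let $S$ be the surface obtained from $\Sigma$ by removing an open disc slightly smaller than $\Delta_s$. From the midpoint of each side of $\Delta_s$ draw a short line inwards to $\partial S$. These lines and the segments form disjoint curves in $S$, the \emph{interfaces} of $A$ at level $s$. Each is either a closed \emph{loop} or an \emph{arc} with its ends on $\partial S$. The interfaces divide $S$ into \emph{regions}. Each region is black or white, according to the vertices it contains, and each interface has a black region on one side and a white region on the other.

For an ensemble $\tau=(s,B)$, the boundary components of the ribbon subgraph $A$ of $\G_\tau$ are the loops, together with the curves formed by joining up the ends of the arcs inside $\Delta_s$. These \emph{joins} depend only on $B$. There is one around each black corner outside $B$, and one from each corner in $B$ to the next. All but at most $K$ of them connect consecutive ends on $\partial S$.

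\begin{definition}
A \emph{label} of level $s$ and size at most $k$ is a pair $\ell=(P,L)$. Here $P$ is the set of tiles on at most $k$ paths of $T$, each directed towards the root, and $L$ is a set of at most $k$ sides. For $A\subseteq E_s$, let $\Gamma_\ell(A)$ be the set of interfaces at level $s$ that pass through a tile of $P\cap E_s$ or cross a side in $L$. Let $F\subseteq E_s$ be the set of tiles through which these interfaces pass. The \emph{view} of $A$ from $\ell$ is the event
\[
Y=\{A' : A'\cap F=A\cap F\}.
\]
\end{definition}

Every member of $Y$ has the same set $\Gamma_\ell$. Consequently the views from $\ell$ form a partition, and we may speak of the \emph{arcs of a view}, meaning the arcs in $\Gamma_\ell$. We regard a view of level $s$ as an event for any ensemble $\tau$ of level at most $s$. Let $\G_\tau[Y]$ be the ribbon graph obtained from $\G_\tau$ by contracting $A\cap F$ and deleting $F\ba A$. Conditioning $\mu_\tau$ on $Y$ gives the measure of $\G_\tau[Y]$.

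\section{Constructing the approximation scheme}\label{s.3}

\subsection{Two properties of views}

We need views that cut the graph into small pieces, and we need their probabilities to be controlled by those in our ensembles.

\begin{definition}
Put $\kappa=K+4g+10$. A ribbon graph is \emph{narrow} if its edge set can be partitioned into two sets, each of size at most $2m/3$, that are joined by at most $\kappa$ edges of its medial graph.
\end{definition}

Narrowness can be tested in polynomial time, by trying each set of at most $\kappa$ medial edges. Call a label \emph{short} if it has size at most $2g+3$. There are $m^{O(g+1)}$ short labels.

\begin{proposition}[Separation]\label{p.sep}
For every $s$ and $A\subseteq E_s$ there is a short label of level $s$ from which the view $Y$ of $A$ has at most $4g+6$ arcs, and for which $\G_\tau[Y]$ is narrow for every ensemble $\tau$ of level $s-1$ or $s$.
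\end{proposition}

\begin{proposition}[Comparison]\label{p.comp}
The constant $K$ can be chosen, depending only on $g$, so that the following holds. Let $Y$ and $Y'$ be views from short labels of levels $s$ and $s+1$, each with at most $4g+6$ arcs. Then there is an ensemble $\sigma$ of level $s$ such that
\[
\mu_\tau(Y\cap Y')\lesssim\mu_\sigma(Y\cap Y')
\]
for every ensemble $\tau$ of level at most $s$.
\end{proposition}

Both propositions are proved in Section~\ref{s.5}. They are used only to analyse the algorithm, which does not have to find the label or the ensemble that they provide.

\subsection{Sampling from narrow ribbon graphs}\label{s.trial}

In this subsection and the next, we assume access to a fixed table of estimates. For each connected ribbon graph $\h$ of Euler genus at most $g$, whose edges are at most $2m/3$ of the edges of $\G$ with their activities, the table gives $Z(\h)$ within a factor $e^{1/M^3}$. Multiplying over components, and treating isolated vertices exactly, we get estimates $\hat Z(\h)$ within a factor $e^{1/M^2}$ for disconnected $\h$ as well.

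A \emph{trial} for $\h$ with \emph{bound} $U$ is a random procedure that returns each $A\subseteq E(\h)$ with probability exactly $\wt(A)/U$, and otherwise fails.

\begin{lemma}\label{l.trial}
For each narrow $\h=\G_\tau[Y]$ we can compute a number $U$ with $Z(\h)\leq U\lesssim Z(\h)$, and perform a trial with bound $U$, using polynomially many operations and table entries. The number $U$ depends only on $\h$ and the table.
\end{lemma}

\begin{proof}
First consider a ribbon graph $\h$ with at most $2m/3$ edges. Decide its edges in turn. If $\h'$ is the current minor, open the next edge $e$ with probability
\[
\frac{\lambda_e\hat Z(\h'/e)}{\hat Z(\h'\ba e)+\lambda_e\hat Z(\h'/e)},
\]
and contract or delete it accordingly. We can compute the probability $p(A)$ of the resulting set, and $p(A)\geq e^{-2/M}\mu_\h(A)$. Return $A$ with probability $\wt(A)/(2\hat Z(\h)p(A))$, which is at most $1$. This is a trial with bound $2\hat Z(\h)\leq3Z(\h)$.

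Now let $\h$ be narrow, with partition $(F_1,F_2)$ chosen by a fixed rule. Put $\h_1=\h\ba F_2$ and $\h_2=\h\ba F_1$. The boundary components of $A\subseteq E(\h)$ traverse each medial edge once, so at most $\kappa$ of them use a medial edge between $F_1$ and $F_2$. The number of the others is a function of $A\cap F_1$ plus a function of $A\cap F_2$. Hence
\[
\delta(A):=b(A)+b(\emptyset)-b(A\cap F_1)-b(A\cap F_2)
\]
satisfies $|\delta(A)|\leq2\kappa$. Run trials for $\h_1$ and $\h_2$, with bounds $U_1$ and $U_2$. If both succeed, return the union $A$ of their outputs with probability $t^{\delta(A)-2\kappa}$. This is a trial with bound $U=U_1U_2\,t^{2\kappa-b(\emptyset)}$, and it succeeds with probability at least $t^{-4\kappa}/9$.
\end{proof}

\subsection{A Markov chain on the ensembles}

Fix a level $s_0$. Suppose that for each ensemble $\tau$ of level at least $s_0$ we have a number $\zeta_\tau$ within a factor $2t^2$ of $Z_\tau$. The states of the chain are the pairs $(\tau,A)$, where $\tau$ is such an ensemble and $A\subseteq E(\G_\tau)$. Put
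\[
\pi(\tau,A)\ \propto\ \wt_\tau(A)/\zeta_\tau .
\]
Then $\mu_\tau(A)\lesssim\pi(\tau,A)$.

From $(\tau,A)$ the chain stays where it is with probability $1/2$. Otherwise it does the following, staying where it is if any check or trial fails.
\begin{enumerate}
\item Choose uniformly a short label $\ell$, and an ensemble $\tau'$ of level at least $s_0$. Check that the level of $\ell$ is at least the levels of $\tau$ and $\tau'$.
\item Find the view $Y$ of $A$ from $\ell$. Check that $\G_\tau[Y]$ and $\G_{\tau'}[Y]$ are narrow, and compute their bounds $U$ and $U'$.
\item Continue with probability $\min\{1,\,U'\zeta_\tau/(U\zeta_{\tau'})\}$.
\item Run the trial for $\G_{\tau'}[Y]$. Move to $(\tau',A')$, where $A'$ consists of its output and the open edges fixed by $Y$.
\end{enumerate}

Let $C$ be the set of open edges fixed by $Y$. For $A,A'\in Y$, the probability flow from $(\tau,A)$ to $(\tau',A')$ that uses $\ell$ is a constant multiple of
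\begin{equation}\label{e.flow}
\frac{\wt_\tau(A)\wt_{\tau'}(A')}{\lambda^C}\,
\min\Big\{\frac1{\zeta_\tau U'},\frac1{\zeta_{\tau'}U}\Big\}.
\end{equation}
This is symmetric in the two states, so the chain is reversible with respect to $\pi$. Let $\D$ be its Dirichlet form.

We have $\lambda^CU\lesssim Z_\tau\mu_\tau(Y)$, and similarly for $U'$. So \eqref{e.flow} shows that, for any fixed $\ell,\tau,\tau'$ passing step (1) and any function $f$,
\begin{equation}\label{e.dir}
\sum_Y\min\{\mu_\tau(Y),\mu_{\tau'}(Y)\}\;
\Ex\big[(f(\tau,A)-f(\tau',A'))^2\big]\lesssim\D(f).
\end{equation}
The sum is over the views from $\ell$ that pass step (2). The sets $A$ and $A'$ are independent, with laws $\mu_\tau(\cdot\mid Y)$ and $\mu_{\tau'}(\cdot\mid Y)$.

\begin{theorem}[Spectral gap]\label{t.gap}
Every function $f$ on the states satisfies $\Var_\pi f\lesssim\D(f)$.
\end{theorem}

\begin{proof}
Let $*$ be the ensemble $(m,\emptyset)$, and let $f_*$ be the value of $f$ at its only state. It suffices to show, for each ensemble $\tau$ of level $s\geq s_0$, that
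\begin{equation}\label{e.goal}
\Ex\big[(f(\tau,A)-f_*)^2\big]\lesssim\D(f),\qquad\text{where } A\text{ has law }\mu_\tau .
\end{equation}

For $s\leq i\leq m$, let $\ell_i$ and $Y_i$ be a label and view given by Proposition~\ref{p.sep} for $A\cap E_i$. Define events $X_i$ and ensembles $\sigma_i$ as follows.
\begin{itemize}
\item Put $X_{s-1}=\{A\}$ and $\sigma_{s-1}=\tau$.
\item For $s\leq i<m$, put $X_i=Y_i\cap Y_{i+1}$, and let $\sigma_i$ be given by Proposition~\ref{p.comp}.
\item Put $X_m=Y_m$, which is the certain event, and $\sigma_m=*$.
\end{itemize}
In every case
\begin{equation}\label{e.dom}
\mu_\tau(X_i)\lesssim\mu_{\sigma_i}(X_i).
\end{equation}
Let $a_i$ be the mean of $f(\sigma_i,\cdot)$ under $\mu_{\sigma_i}(\cdot\mid X_i)$. Then $a_{s-1}=f(\tau,A)$ and $a_m=f_*$. By Cauchy--Schwarz, it is enough to show that $\Ex[(a_{i-1}-a_i)^2]\lesssim\D(f)$ for $s\leq i\leq m$.

Fix $i$. Partition the sets $A$ according to the values of $\sigma_{i-1}$, $\sigma_i$, and those of $\ell_{i-1},\ell_i,\ell_{i+1}$ that are defined. There are polynomially many classes, so we need consider only one class $\mathcal A$. Let $j\in\{i-1,i\}$. As $A$ ranges over $\mathcal A$, the distinct values of $X_j$ are disjoint events, and each lies in the corresponding view $Y_i$. Moreover $\G_{\sigma_j}[Y_i]$ is narrow.

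Let $b_j$ be the mean of $f(\sigma_j,\cdot)$ under $\mu_{\sigma_j}(\cdot\mid Y_i)$. By \eqref{e.dom}, Jensen's inequality, and \eqref{e.dir} with both ensembles equal to $\sigma_j$,
\[
\Ex\big[1_{\mathcal A}(a_j-b_j)^2\big]
\lesssim\sum_{X_j}\mu_{\sigma_j}(X_j)(a_j-b_j)^2
\leq\sum_{Y_i}\mu_{\sigma_j}(Y_i)\Var_{\mu_{\sigma_j}}(f\mid Y_i)
\lesssim\D(f).
\]
Here the sums are over the values taken on $\mathcal A$. Also, summing \eqref{e.dom} over the events $X_j$ that lie in a given view $Y$ shows that
\[
\mu_\tau(\mathcal A\cap Y)\lesssim\min\{\mu_{\sigma_{i-1}}(Y),\mu_{\sigma_i}(Y)\}.
\]
Hence \eqref{e.dir}, for the ensembles $\sigma_{i-1}$ and $\sigma_i$, gives $\Ex[1_{\mathcal A}(b_{i-1}-b_i)^2]\lesssim\D(f)$. Together these bounds control $a_{i-1}-a_i$, and \eqref{e.goal} follows.
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{t.rg}]
Keep $M$ fixed throughout. We first construct a procedure that, for connected $\G$, estimates $Z(\G)$ within a factor $e^{1/M^3}$ with probability at least $3/4$. Taking the median of $O(\log(1/\eta))$ runs reduces the failure probability to $\eta$. For $m<3$ we compute exactly.

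Let $m\geq3$, and assume for now that the table of Section~\ref{s.trial} is available. For $s=m,m-1,\dots,1$ we estimate $Z_\tau$ for all ensembles of level $s$. At level $m$ the values are known exactly.

Let $\tau=(s,B)$ with $s<m$. By adding the new black corner to $B$ if necessary, we obtain an ensemble $\tau^+$ of level $s+1$. Changing the state of $e_{s+1}$ changes $b$ by at most one, and so does adding one corner to $B$. Thus $Z_\tau$ is within a factor $t^2$ of $(1+\lambda_{e_{s+1}})Z_{\tau^+}$. The estimates already obtained therefore provide numbers $\zeta_\tau$ as required for the chain with $s_0=s$.

The logarithm of the least stationary probability is polynomially bounded in $M$. So, by Theorem~\ref{t.gap}, the chain mixes in $M^{O(1)}$ steps. Each ensemble has stationary probability $\pi(\tau)\geq M^{-O(1)}$, and
\[
Z_\tau=Z_*\,\frac{\zeta_\tau\,\pi(\tau)}{\zeta_*\,\pi(*)} .
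\]
With $M^{O(1)}$ independent runs we therefore estimate every $Z_\tau$ at level $s$ within a factor $e^{1/M^3}$, with failure probability at most $1/(10m)$. Errors do not accumulate, since the preceding formula is exact whatever numbers $\zeta_\tau$ are used. Finally, $Z(\G)=Z(\G\ba e_1)+\lambda_{e_1}Z(\G/e_1)$.

This procedure reads at most $N=M^{O(1)}$ table entries. We compute each entry by recursion when it is first needed, with failure probability at most $1/(10N)$, and store it. Imagine a second table in which every inaccurate entry is replaced by the true value. The analysis above applies to the second table, and the two executions differ with probability at most $1/10$. So the procedure succeeds with probability at least $3/4$. Its running time satisfies
\[
R(m)\leq M^{O(1)}\big(1+R(\lfloor2m/3\rfloor)\big),
\]
and hence $R(m)=M^{O(\log m)}$.

We now have estimates for all minors of the input $\G$. The first paragraph of the proof of Lemma~\ref{l.trial} turns them into a trial for $\G$ itself, with a known bound $U\leq3Z(\G)$. It succeeds with probability $Z(\G)/U$, so $O(\varepsilon^{-2})$ trials estimate $Z(\G)$. The output of a successful trial has law $\mu_\G$. Making the failure probabilities of the estimates small enough costs a factor logarithmic in $M/\varepsilon$. This factor can be absorbed into the stated bound, since sampling needs only $O(1+\log(1/\varepsilon))$ trials and estimation can tolerate a constant total failure probability. Indeed, in the latter case we may compute a fresh set of estimates for each trial, returning $U$ on success and $0$ on failure, provided that this has relative bias at most $\varepsilon/4$; the resulting factor $\log(M/\varepsilon)$ is absorbed when $\varepsilon\geq2^{-m}$, and for smaller $\varepsilon$ we sum the $2^m$ terms of $Z(\G)$ directly.
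\end{proof}

\section{The full family of topological Tutte polynomials}\label{s.4}

We recall the definitions from \cite{HM}. A graph in a pseudo-surface is presented as a ribbon graph $\G$ with a partition $\V$ of its vertices and a partition $\B$ of its boundary components. These record the pinch points and the regions of the embedding. The graphs $\G/\V$ and $\G^*/\B$ are obtained by identifying the vertices in each class. Put $\rho(A)=r(A)+\frac12\gamma(A)$ and
\begin{align*}
r_1(A)&=r_{\G/\V}(A), & r_3(A)&=r_{\G^*/\B}(E)-r_{\G^*/\B}(E\ba A),\\
r_2(A)&=\rho(A)-r_1(A), & r_4(A)&=|A|-\rho(A)-r_3(A).
\end{align*}
Then
\[
T_{ps}(\G;w,x,y,z)=\sum_{A\subseteq E}w^{r_1(E)-r_1(A)}x^{r_2(E)-r_2(A)}y^{r_3(A)}z^{r_4(A)} .
\]
Setting $w=x$ gives $T_s$, setting $y=z$ gives $T_{cps}$, and doing both gives $T_{cs}$.

We need one consequence of Euler's formula, both here and in Section~\ref{s.5}. Suppose that a graph with $c\geq1$ components is embedded in a connected surface of Euler genus at most $g$, with $f$ faces and $b$ facial walks. Its vertices and edges contribute at most $2c-b$ to the Euler characteristic, and its faces contribute at most $2f-b$. Therefore
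\begin{equation}\label{e.walks}
b-f\leq c-1+g/2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $g$ be the Euler genus of the surface obtained by resolving the pinch points of $\check\Sigma$. The number $p=|V|-|\V|$ depends only on $\check\Sigma$, and $0\leq r_2(A)\leq p+g/2$ for all $A$.

For the dual, the difference $r_{\G^*}(X)-r_{\G^*/\B}(X)$ is non-negative and non-decreasing in $X$. Its value at $E$ is at most $g/2$, by \eqref{e.walks} applied to each component of the surface that meets the graph. Thus $0\leq r_{2,\G^*}(X)\leq g$. Euler's formula gives $r_4(A)=r_{2,\G^*}(E)-r_{2,\G^*}(E\ba A)$, as noted in \cite{HM}, and so $|r_4(A)|\leq g$.

Put $t=\sqrt{wy}$, and give every edge the activity $\sqrt{y/w}$. Since $\rho(A)=\frac12(|A|+|V|-b(A))$, we have
\begin{equation}\label{e.ps}
T_{ps}(\G;w,x,y,z)=w^{\rho(E)}t^{-|V|}\,Z(\G)\;
\Ex_{\mu_\G}\big[(x/w)^{r_2(E)-r_2(A)}(z/y)^{r_4(A)}\big].
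\end{equation}
The quantity inside the expectation is computable, and lies between two positive constants. If $t\geq1$, Theorem~\ref{t.rg} estimates $Z(\G)$, and $O(\varepsilon^{-2})$ approximate samples estimate the expectation.

If $t<1$, use \eqref{e.rc} to replace $\mu_\G$ in \eqref{e.ps} by the random-cluster measure of the underlying graph, with $q=t^2$. This adds a factor $t^{-\gamma(A)}$ inside the expectation, which again lies between positive constants. For $0<q\leq1$ the random-cluster model on any graph has fully polynomial counting and sampling algorithms \cite{ALOV}, and we finish as before. The other three polynomials are specialisations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
Let $\G$ be a ribbon neighbourhood of the embedded graph. The term of $A$ in $T(G;x+1,y+1)$ is $x^{r(E)-r(A)}y^{|A|-r(A)}$. This is its term in $T_{cs}(\G;x,y)$ multiplied by $x^{(\gamma(A)-\gamma(E))/2}y^{\gamma(A)/2}$, a factor lying between positive constants. So the preceding proof applies. The Potts partition function is a known multiple of such an evaluation \cite{Gr}.
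\end{proof}

\section{Proofs for Section~\ref{s.3}}\label{s.5}

In a tile, a \emph{rung} is a short curve through the centre that joins its two segments.

\subsection{Separation}

The following is the usual separator argument for graphs on surfaces \cite{LT,GHT,DMW}.

\begin{lemma}\label{l.paths}
Let $H$ be a connected graph of Euler genus at most $g$, with non-negative vertex weights and a rooted spanning tree $T'$. There are at most $2g+3$ paths of $T'$ ending at the root whose removal leaves no component with more than half of the total weight.
\end{lemma}

\begin{proof}
Embed $H$ cellularly. Triangulate it by adding a vertex of weight zero in each face, and attach the new vertices to $T'$ as leaves. Choose a spanning tree $T^*$ of the dual that crosses no edge of $T'$. At most $g$ edges are neither in $T'$ nor crossed by $T^*$. Assign the weight of each vertex to an incident triangle, and choose a triangle $D$ such that each component of $T^*-D$ has at most half of the weight. Remove the paths to the root from the three vertices of $D$, and from the ends of the leftover edges.

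Take a component of $T^*-D$. The boundary of the union of its triangles is an even subgraph consisting of edges of $T'$, leftover edges and edges of $D$. It is therefore a sum of fundamental cycles whose vertices have all been removed. So each remaining vertex has all or none of its incident triangles in this component. It follows that each remaining component of the graph is assigned to a single component of $T^*-D$. Finally, discard the added vertices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.sep}]
Call a tile of $E_s$ \emph{split} if an arc of $A$ passes through it. We form a graph $H$ embedded in $\Sigma$. Start with the interfaces and $\partial S$. Place a vertex at each end of each arc, and join all these vertices to a root inside $\Delta_s$. In a split tile, put a vertex on each segment and join the two by a rung. In an unsplit tile, pinch the two segments together into one vertex. Give each tile weight one, placed on one of its vertices.

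Define a spanning tree $T'$ by choosing parents as follows.
\begin{itemize}
\item The parent of an end of an arc is the root.
\item Any other vertex on an arc has as its parent the next vertex along that arc, in a fixed direction.
\item A vertex of a split tile that is not on an arc has its parent across the rung.
\item The vertex of an unsplit tile has its parent across the side leading to the tile's parent in $T$. This is not a side of $\Delta_s$, since the tile is unsplit.
\end{itemize}
Thus a path to the root from a vertex in a tile follows $T$ as far as the first split tile. It may then cross one rung, after which it follows a single arc to $\partial S$.

Let $N$ be the union of the paths given by Lemma~\ref{l.paths}. For each one that starts in a tile, put into $P$ the tiles of its initial part, up to and including the first split tile. For each one that starts on $\partial S$, put the corresponding side into $L$. Then $\ell=(P,L)$ is short, and $\Gamma=\Gamma_\ell(A)$ has at most $4g+6$ arcs. Every interface through a vertex of $N$ belongs to $\Gamma$. In particular, no tile left free by the view $Y$ contains a vertex of $N$.

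Let $\tau$ have level $s$. An edge of the medial graph of $\G_\tau[Y]$ is a curve between two free tiles, made of parts of interfaces and joins. The interfaces in $\Gamma$ pass through no free tile. So a medial edge that uses part of one is using the whole of an arc in $\Gamma$, and there are at most $4g+6$ such medial edges. At most $K$ others use a join between non-consecutive ends. Each remaining medial edge gives a walk in $H-N$.

Every component of $H-N$ has weight at most $|E_s|/2$, so the components can be arranged in two groups, each of weight at most $2|E_s|/3$. At most $K+4g+6$ medial edges run between the groups.

If $\tau$ has level $s-1$, there is one further free tile $e_s$. We add it to the smaller group, and count separately the at most four medial edges incident with it. The remaining medial edges are dealt with as before.
\end{proof}

\subsection{A comparison of boundary conditions}

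The next lemma concerns abstract graphs. It treats an event that acts as a wired boundary on one part of the graph and as a free boundary on another. The wiring $\alpha$ is allowed to link the two parts in any way.

\begin{lemma}\label{l.comp}
Let $q\geq1$, and let $(V,E)$ be a graph with a set $\partial\subseteq V$. Let $E=E_+\sqcup E_-\sqcup E_0$, let $R_0\subseteq E_0$, and let $V_+,V_-$ be disjoint sets of vertices. Suppose that
\begin{enumerate}
\item $\partial\subseteq V_+\cup V_-$, and the edges in $E_\pm$ have both ends in $V_\pm$;
\item no edge of $R_0$ is incident with $V_-$;
\item some set $W\subseteq V_+$ meets $\partial$, contains every vertex of $V_+$ incident with $E_0$, and meets at most $h$ components of $(V,R_0)$.
\end{enumerate}
Let $\beta$ be the complete graph on $\partial\cap V_+$, and let $\ev$ be the event that $A\cap E_0=R_0$. Then every wiring $\alpha$ on $\partial$ satisfies $\phi^\alpha(\ev)\leq q^{2h}\phi^\beta(\ev)$.
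\end{lemma}

\begin{proof}
Let $X$ be the complete graph on $W$. Write $A=U\cup R$, with $U\subseteq E_+\cup E_-$ and $R\subseteq E_0$, and put
\[
\Phi(A)=q^{r(A\cup\beta)-r(A\cup\alpha)},\qquad
\Psi(U)=q^{r(U\cup X\cup\beta)-r(U\cup X\cup\alpha)} .
\]
Since $\phi^\alpha$ is proportional to $\Phi\,\phi^\beta$,
\begin{equation}\label{e.ratio}
\frac{\phi^\alpha(\ev)}{\phi^\beta(\ev)}=\frac{\phi^\beta[\Phi\mid\ev]}{\phi^\beta[\Phi]},
\end{equation}
where square brackets denote expectations. Let $\nu$ be the measure proportional to $v^Uq^{-r(U\cup X\cup\beta)}$. It is the product of the measure on $E_+$ with $W\cup(\partial\cap V_+)$ wired together, and the measure on $E_-$ with no wiring.

We first bound the numerator of \eqref{e.ratio}. The edges of $R_0$ meet $V_+\cup V_-$ only in $W$, and connect $W$ into at most $h$ classes. So for $\xi\in\{\alpha,\beta\}$ and all $U$,
\[
0\leq r(U\cup X\cup\xi)+c-r(U\cup R_0\cup\xi)\leq h,\qquad\text{where } c=r(R_0\cup X)-r(X).
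\]
Hence $\Phi\leq q^h\Psi$ on $\ev$, and the law of $U$ under $\phi^\beta(\cdot\mid\ev)$ is at most $q^h\nu$. The numerator is therefore at most $q^{2h}\nu[\Psi]$.

For the denominator, we claim that $\Phi(U\cup R)\geq\Psi(U)$ for every $R$. Contract $U$, and let $r'$ be the resulting rank function. Let $\beta_1$ consist of the edges of $\beta$ whose ends both lie in components of $(V,U)$ that meet $W$. A component that meets $\partial\cap V_+$ but not $W$ is incident with no edge of $R\cup X$. Thus
\[
r'(R\cup\beta)-r'(R\cup\beta_1)=r'(X\cup\beta)-r'(X),
\]
both sides being the number of such components. A component that meets $W$ but not $\partial$ is incident with no edge of $\alpha$. Using this after submodularity, we get
\[
r'(R\cup\alpha)-r'(R\cup\beta_1)\leq r'(\alpha\cup\beta_1)-r'(\beta_1)=r'(X\cup\alpha)-r'(X).
\]
Subtracting the previous equation proves the claim.

If the ends of $e\in E_+$ are connected in $U\cup X\cup\alpha$, then they are connected in $U\cup X\cup\beta$. For $e\in E_-$ the reverse implication holds. So $\Psi$ is decreasing in $U\cap E_+$ and increasing in $U\cap E_-$.

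Under $\phi^\beta$, given all edges outside $E_+$, the set $U\cap E_+$ has a random-cluster law with a wiring on $W\cup(\partial\cap V_+)$. This law is stochastically below the corresponding factor of $\nu$. Replacing $U\cap E_+$ by an independent sample from that factor therefore does not increase the mean of $\Psi$. Similarly, the law of $U\cap E_-$ is stochastically above the other factor of $\nu$, so replacing it next does not increase the mean either. Thus $\phi^\beta[\Phi]\geq\phi^\beta[\Psi]\geq\nu[\Psi]$, and the lemma follows from \eqref{e.ratio}.
\end{proof}

\subsection{Comparison of views}

At level $s$ we consider random-cluster measures on $(V,E_s)$, with the parameters in \eqref{e.rc}. For a set $B$ of black corners of $\Delta_s$, let $\phi^B$ be the measure in which the vertices at these corners are wired together.

\begin{lemma}\label{l.view}
For each $k$ there is a $K=K(g,k)$ with the following property. Let $Y$ be a view of level $s$, from a label of size at most $k$, with at most $k$ arcs. Then every wiring $\alpha$ of the boundary vertices satisfies
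\[
\phi^\alpha(Y)\lesssim\sum_B\phi^B(Y),
\]
where the sum is over the ensembles $(s,B)$. The implied constant may depend on $k$.
\end{lemma}

\begin{proof}
In this proof, bounds on numbers of objects depend only on $g$ and $k$. Fix $A\in Y$. For a label $\ell=(P,L)$, let $\Lambda$ be the union of $\partial S$, the interfaces in $\Gamma_\ell(A)$, and the rungs of the tiles in $P\cap E_s$. A \emph{zone} is a face of $\Lambda$ in $S$ that is incident with $\partial S$. Removing the portions along $\partial S$ from the facial walks of the zones leaves a set of walks, which we call \emph{walls}. When pushed slightly into its zone, a wall crosses no interface. It therefore lies in a single region, and we give it the colour of that region.

Suppose that $\ell$ has bounded size, and that $\Gamma_\ell(A)$ has a bounded positive number $a$ of arcs. Then $\Lambda$ has boundedly many components, and there are at most $2a$ zones. By \eqref{e.walks}, the zones have boundedly many facial walks in total. These are cut along only $2a$ portions of $\partial S$, so the number of walls is bounded. Call $\ell$ \emph{good} for $A$ if, in addition, all the walls of each zone have the same colour.

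\smallskip
We first show that the given label can be made good by adding boundedly many sides to $L$. Begin by adding a side of $\Delta_s$, so that there is an arc. Let $\mathcal T$ be the graph whose vertices are the regions of $A$ and whose edges are all of its interfaces. It is connected, and properly coloured black and white. Collapsing the regions maps $S$ onto $\mathcal T$, surjectively on first homology, so $\mathcal T$ has cycle rank at most $g$.

Mark the regions that contain walls. Choose at most $g$ edges whose deletion leaves a spanning tree, and mark their ends. In the least subtree containing the marked vertices, mark also the vertices of degree at least three. This subtree is now divided into boundedly many paths with marked ends. On each path whose ends have different colours, choose the edge at its black end. After all the chosen edges are deleted from $\mathcal T$, the marked vertices and the ends of chosen edges in any one component all have the same colour.

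Add to $L$ one side crossed by each chosen interface. Each new zone lies in an old zone, and it meets only regions from one of the components just described. Each of its walls either runs beside a chosen interface or is part of an old wall. So all its walls have the same colour, and the enlarged label $\ell^*$ is good.

\smallskip
Now use the zones of $\ell^*$, each with the colour of its walls. Write $\Gamma^*=\Gamma_{\ell^*}(A)$. Let $V_+$ and $V_-$ be the sets of vertices of $\G$ in black and white zones, respectively. Let $E_+$ and $E_-$ be the sets of tiles of $E_s$ that are not met by $\Gamma^*$ and lie in black and white zones, respectively. Put $E_0=E_s\ba(E_+\cup E_-)$ and $R_0=A\cap E_0$, and let $\partial$ be the set of boundary vertices. We check the hypotheses of Lemma~\ref{l.comp}. The first is immediate.

Let $u\in V_+\cup V_-$ be a corner of a tile $e\in E_0$. Then $\Gamma^*$ meets $e$, since otherwise $e$ would lie in the zone of $u$. There are two cases.
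\begin{itemize}
\item A side of $e$ at this corner is crossed by $\Gamma^*$. Following the side from $u$ to its midpoint, we reach a black wall of the zone of $u$.
\item Neither side at this corner is crossed by $\Gamma^*$. Then $e$ is closed, and only its segment at the opposite corner lies in $\Gamma^*$. From $u$ we reach the white side of that segment without crossing $\Lambda$, so the zone of $u$ has a white wall.
\end{itemize}
An open tile is always in the first case, which proves the second hypothesis. A vertex of $V_+$ is also always in the first case, so it is the black end of a side crossed by a black wall. The black ends of consecutive sides crossed by a black wall are either equal or joined by an edge of $R_0$. Thus the vertices of $V_+$ incident with $E_0$ lie in boundedly many components of $(V,R_0)$. There is a boundary vertex in $V_+$, on the black side of an end of an arc in $\Gamma^*$. Including it in $W$ gives the third hypothesis, with $h$ bounded.

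The black corners of $\Delta_s$ in black zones form a set $B$ with at most twice as many intervals as $\Gamma^*$ has arcs. Take $K$ to be a bound for this number. Lemma~\ref{l.comp} now gives
\[
\phi^\alpha(\ev)\leq q^{2h}\phi^B(\ev),\qquad\text{where }\ev=\{A':A'\cap E_0=R_0\}\subseteq Y .
\]

Every member of $\ev$ has the same $\Gamma^*$, zones and walls for the label $\ell^*$, and hence gives the same event $\ev$. So the distinct events arising from one label $\ell^*$ are disjoint. We have shown that these events cover $Y$ as $\ell^*$ ranges over polynomially many labels. Summing over them proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.comp}]
Put $e=e_{s+1}$. Form a label of level $s+1$ by taking the union of the two given labels, and adding the sides of $e$. An interface at level $s$ either avoids $e$ and is an interface at level $s+1$, or is cut by $e$ into arcs that end at sides of $e$. It follows that $Y\cap Y'$ is a disjoint union of events $I\cap Y''$, where $I$ specifies the state of $e$ and $Y''$ is a view from the new label. Each such view has at most $2(4g+6)+4$ arcs. Choose $K$ by applying Lemma~\ref{l.view} with $k=8g+16$.

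Let $p_I$ be $\lambda_e/(1+\lambda_e)$ if $I$ says that $e$ is open, and $1/(1+\lambda_e)$ otherwise. In any ensemble of level at most $s$, the probability of $I$ is within a factor $t$ of $p_I$.

Let $\tau$ be such an ensemble, and condition on its edges outside $E_{s+1}$. The open ones among these, together with the corners wired by $\tau$, induce a wiring of the boundary vertices at level $s+1$. By \eqref{e.rc} and Lemma~\ref{l.view},
\[
\mu_\tau(I\cap Y'')\lesssim p_I\max_\alpha\phi^\alpha(Y'')\lesssim p_I\sum_B\phi^B(Y''),
\]
where $(s+1,B)$ ranges over the ensembles of level $s+1$.

For each $B$, discarding the new black corner of $\Delta_{s+1}$ gives an ensemble $\sigma$ of level $s$. The wiring induced by $\sigma$ and $I$ differs from that of $B$ by at most two edges, namely $e$ and one edge to the discarded corner. Therefore $p_I\phi^B(Y'')\lesssim\mu_\sigma(I\cap Y'')$. Summing over the events $I\cap Y''$, we obtain
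\[
\mu_\tau(Y\cap Y')\lesssim\sum_\sigma\mu_\sigma(Y\cap Y'),
\]
where the sum is over the ensembles of level $s$. There are polynomially many of these, so one that maximises $\mu_\sigma(Y\cap Y')$ has the required property.
\end{proof}

\end{document}
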